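\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Map}{\operatorname{Map}}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\A}{{\mathcal A}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Fp}{{\mathbb F}_p}
\newcommand{\W}{{\mathbb W}}
\newcommand{\Hb}{H^{\wedge\bullet+1}}
\newcommand{\ra}{\rightarrow}

\begin{document}

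\title{Frobenius periodicity of the Adams spectral sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kuhn's nonrealization conjectures, the Hopf and Kervaire invariant theorems, and Minami's New Doomsday Conjecture all ask what topology does when the Frobenius is applied many times to an object over the Steenrod algebra. We show that each page of the Adams spectral sequence of a finite spectrum is eventually periodic under the Frobenius: inserting a zero into a long run of zeros in the base $p$ expansion of the internal degree changes neither the groups nor the differentials. It follows that each line of each page is determined by finitely many bidegrees, and that the differentials on a $Sq^0$--family are eventually given by one formula unless their lengths tend to infinity. We also prove the New Doomsday Conjecture for every family that supports a Steenrod operation. The proofs combine the Noetherian property of unstable modules with spherical Witt vectors.
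\end{abstract}

\maketitle

\section{Introduction}

Let $\U$ be the category of unstable modules over the mod $p$ Steenrod algebra $\A$. The Krull filtration of $\U$ measures, roughly, how many nonzero base $p$ digits occur in the degrees in which a module lives \cite{s94,k14}. The Frobenius functor $\Phi$ moves these digits to the left. The nonrealization conjectures of Kuhn \cite{k95}, studied by Schwartz \cite{s98} and by Gaudens and Schwartz \cite{gs}, say that topology cannot follow algebra through indefinitely many applications of $\Phi$. Their prototype is the Hopf invariant one theorem.

In the Adams spectral sequence the role of $\Phi$ is played by $Sq^0$. Minami's New Doomsday Conjecture \cite{minami} asserts that, in positive filtration, a family $x,\ Sq^0x,\ (Sq^0)^2x,\dots$ has only finitely many nonzero members that survive. The families treated so far have each needed their own argument. Adams \cite{adams} showed that $d_2h_{k+1}=h_0h_k^2$. Hill, Hopkins and Ravenel \cite{hhr} showed that $h_k^2$ dies for $k\geq7$. Burklund and Xu \cite{bx} showed that, for large $k$, $d_4(h_k^3)$ is $h_0^3$ times a member of the $g$ family.

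The first and third answers are uniform in $k$, and it is conjectured in \cite{iwx,bx} that the differentials on any family are eventually uniform in this way. The general tool available has been the formulae for differentials on Steenrod operations \cite[Ch.VI]{bmms}. These do not say that $d_r$ commutes with $Sq^0$, and Adams' differential shows that in low degrees it does not.

We prove that in high degrees it does: at all primes, for all finite spectra, and in all filtrations. This gives the conjectured uniformity for differentials of bounded length. We do not prove that the lengths are bounded, and so we do not prove the New Doomsday Conjecture in full.

\subsection{The periodicity theorem}

Let $\cP=\A$ when $p=2$, and $\cP=\A/(\beta)$ when $p$ is odd. Its dual is the sub Hopf algebra $\cP_*=\Fp[\xi_1,\xi_2,\dots]$ of $\A_*$. Write $H^{s,n}(\cP)=\Ext_{\cP}^{s,n}(\Fp,\Fp)$. The Frobenius of $\cP_*$ induces
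$$F:H^{s,n}(\cP)\ra H^{s,pn}(\cP),$$
which is $Sq^0$ when $p=2$.

Throughout, $X$ is a finite spectrum, suspended so that $H^*X$ lies in nonnegative degrees. Its mod $p$ Adams spectral sequence is written $E_r^{s,t}(X)$. The $E_2$--term is a module over $H^{*,*}(\cP)$.

\begin{defn} A pair of integers $(n,t)$ is {\em $K$--separated} if $n>0$ and the largest power of $p$ dividing $n$ is at least $p^K(|t|+1)$.
\end{defn}

For $t\geq0$, this says that in the expansion of $n+t$ a run of at least $K$ zeros lies between the digits of $n$ and those of $t$. Passing to $pn+t$ lengthens the run by one. We first describe the $E_2$--term in such degrees.

\begin{prop}\label{gap prop} Given $X$ and $s$, there exists $K$ such that the following hold whenever $(n,t)$ is $K$--separated.

\noindent{\bf (a)} \ $F:H^{a,n}(\cP)\ra H^{a,pn}(\cP)$ is an isomorphism for $a\leq s$.

\noindent{\bf (b)} \ Multiplication is an isomorphism
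$$\bigoplus_{a+b=s}H^{a,n}(\cP)\otimes E_2^{b,t}(X)\ra E_2^{s,n+t}(X).$$
\end{prop}

This is in the spirit of the generic cohomology of \cite{cpsk}. The effect of inverting $Sq^0$ on the $E_2$--term was studied in \cite{palmieri}. By the proposition, for sufficiently separated $(n,t)$ there is an isomorphism
$$\theta:E_2^{s,n+t}(X)\ra E_2^{s,pn+t}(X),\qquad\theta(x\cdot c)=F(x)\cdot c.$$
It is defined purely algebraically. Our main theorem is that it respects the topology.

\begin{thm}\label{main thm} Given $X$, $s$ and $r\geq2$, there exists $K$ with the following property. If $(n,t)$ is $K$--separated, then $\theta$ preserves the subgroups of cycles and of boundaries that define $E_r$, and so induces the vertical isomorphisms in a commutative square
$$\begin{array}{ccc}
E_r^{s,n+t}(X)&\xrightarrow{\ d_r\ }&E_r^{s+r,n+t+r-1}(X)\\[2pt]
\theta\downarrow\ &&\ \downarrow\theta\\[2pt]
E_r^{s,pn+t}(X)&\xrightarrow{\ d_r\ }&E_r^{s+r,pn+t+r-1}(X).
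\end{array}$$
\end{thm}

Note that $t$ need not be small, and that $K$ depends on neither $n$ nor $t$. Our proof gives no estimate for $K$.

\subsection{Each line of each page is finitely determined}

\begin{thm}\label{finite thm} Given $X$, $s$ and $r$, there exist $D$ and $K$ such that the following hold for $\tau\geq0$.

\noindent{\bf (a)} \ $E_r^{s,\tau}(X)=0$ if $\tau$ has more than $D$ nonzero base $p$ digits.

\noindent{\bf (b)} \ Let $\bar\tau$ be obtained from $\tau$ by shortening to length $K$ every longer run of zeros. Then a composite of maps $\theta$ identifies $E_r^{s,\bar\tau}(X)$, and the differential $d_r$ leaving it, with $E_r^{s,\tau}(X)$ and the differential leaving that.

Thus all the $d_r$--differentials on the $s$--line are determined by those in internal degrees less than $p^{D(K+1)}$, and $\dim E_r^{s,\tau}(X)$ is computed by a finite automaton reading the digits of $\tau$.
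\end{thm}

\subsection{Differentials on families}

Given $x\in H^{*,n}(\cP)$ with $n>0$, we call the sequence $x_k=F^k(x)$ a {\em family}.

\begin{cor}\label{family cor} Let $x_k$ be a family and let $c\in E_2^{*,*}(X)$ be homogeneous. Let $r_k$ be the length of the first nonzero differential on $x_kc$, with $r_k=\infty$ for a permanent cycle. Then either $r_k\ra\infty$, or $r_k$ is eventually equal to some finite $r$. In the second case there are finitely many families $y_{\alpha,k}$ and classes $c_\alpha\in E_2^{*,*}(X)$ such that
$$d_r(x_kc)=\sum_\alpha y_{\alpha,k}\,c_\alpha\neq0\qquad\text{for all large }k.$$
\end{cor}

So if infinitely many members of a family support differentials of bounded length, then all but finitely many support the same differential. This is the prediction of \cite{iwx,bx} in the bounded case, with a finite sum in place of a single product.

\subsection{The limiting spectral sequence}

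Theorem \ref{main thm} lets us define spectral sequences
$$\mathbf E_r^{s,t}(u)=\colim_kE_r^{s,p^ku+t}(X),\qquad u\in\Z[1/p],\ u>0,$$
with colimits taken along $\theta$. We put $\mathbf E_r^{s,t}(0)=E_r^{s,t}(X)$.

Let $O^\bullet$ be the cosimplicial cobar construction on the perfection $\Fp[\xi_i^{1/p^\infty}]$ of $\cP_*$. Let $\W$ denote Lurie's spherical Witt vectors, and let $H=H\Fp$.

\begin{thm}\label{limit thm} $\bigoplus_{u\geq0}\mathbf E_r(u)$ is isomorphic to the spectral sequence of the cosimplicial spectrum $\W(O^\bullet)\wedge\Hb\wedge X$.
\end{thm}

The totalization here is $(\Tot\W(O^\bullet))\wedge X$. One can think of $\Tot\W(O^\bullet)$ as the stable cohomotopy of the classifying space of the perfection of the group scheme $\operatorname{Spec}\cP_*$. Steenrod operations obstruct lifting a cohomology class to cohomotopy, and this leads to our last theorem.

By a {\em basic operation} on $H^{*,*}(\cP)$ we mean one of the $Sq^i$, or of the $\beta^\epsilon P^i$ when $p$ is odd \cite{may}, indexed so that $Sq^0$, or $P^0$, is $F$. Its {\em degree} is the amount by which it raises cohomological degree.

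\begin{thm}\label{doomsday thm} Let $x_k=F^k(x)$ be a family, and let $P$ be a basic operation of degree $d>0$ such that $F^k(Px)\neq0$ for all $k$. Then there exists $r\leq d+1$ such that, in the Adams spectral sequence of the sphere, $d_r(x_k)\neq0$ for all large $k$.
\end{thm}

For example, at the prime $2$, the New Doomsday Conjecture holds for every family with $x_k^2\neq0$ for all $k$.

\subsection{Organization of the paper}

Section \ref{unstable section} contains what we need about unstable modules, and Proposition \ref{gap prop} is proved in \S\ref{E2 section}. Spherical Witt vectors and ultraproducts are reviewed in \S\ref{witt section}. Theorem \ref{main thm} is proved in \S\ref{main section}, and its consequences are drawn in \S\ref{consequences section}. In \S\ref{operations section} we prove Theorem \ref{doomsday thm} and give examples.

\section{Background: unstable modules}\label{unstable section}

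\subsection{Small modules}

Let $e=1$ and $P^i=Sq^i$ when $p=2$, and let $e=2$ when $p$ is odd. We regard $\cP$--modules as $\A$--modules. Such a module is unstable exactly when $P^ix=0$ for $ei>|x|$.

\begin{defn} An $\A$--module is {\em small} if it is finitely generated, it is concentrated in nonnegative degrees, and some suspension of it is unstable.
\end{defn}

Finite modules in nonnegative degrees are small. Submodules of finitely generated unstable modules are finitely generated \cite[\S1.8]{s94}. Thus finite sums and subquotients of small modules are small.

Let $\Lambda\subset H^*(B\Z/p)$ be the span of $y,y^p,y^{p^2},\dots$, where $y$ is the polynomial generator, of degree $e$.

\begin{lem}\label{tensor lem} If $N$ is small, so is $\Lambda\otimes N$.
\end{lem}
\begin{proof} Only finite generation is at issue. $\Lambda\otimes N$ is generated by the elements $y^{p^i}\otimes x$, with $x$ in a finite generating set of $N$. For large $i$ we have $P^{p^i}x=0$, and so $P^{p^i}(y^{p^i}\otimes x)=y^{p^{i+1}}\otimes x$.
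\end{proof}

\subsection{Two normal subalgebras}

Let $\E\subset\cP$ be the normal sub Hopf algebra dual to $\cP_*/(\xi_1^p,\xi_2^p,\dots)$. It is a polynomial algebra, truncated at height $p$, on the span $L$ of the Milnor primitives $P^0_t$, $t\geq1$. The quotient $\cP/\!/\E$ is $\cP$ with its degrees multiplied by $p$, and $P^{pi}$ projects to $P^i$.

When $p$ is odd, let $\E'\subset\A$ be the exterior algebra on the span $L'$ of the $Q_i$, $i\geq0$. Then $\A/\!/\E'=\cP$.

\begin{lem}\label{tor lem} If $N$ is a small $\cP$--module, then $\Tor_j^{\E}(\Fp,N)$ is a small $\cP$--module. If $p$ is odd and $N$ is a small $\A$--module, then $\Tor_j^{\E'}(\Fp,N)$ is a small $\cP$--module.
\end{lem}
\begin{proof} Let $\cP$ act on $\E$ by conjugation. Since $P_t^0y=y^{p^t}$, and $L$ kills $p$th powers, evaluation on $y$ is a $\cP$--linear embedding $L\ra\Sigma^{-e}\Lambda$. By Lemma \ref{tensor lem}, each $L^{\otimes a}\otimes N$ is small.

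The $\cP$--module $\Tor^{\E}_*(\Fp,N)$ is the homology of the bar complex $\bar\E^{\otimes*}\otimes N$, with the diagonal action. Filter this by total polynomial degree $a$ in $L$. The associated graded complex has homology $\Tor_*^{\E}(\Fp,\Fp)\otimes N$, which in homological degree $j$ vanishes for $a>pj$. Thus $\Tor_j^{\E}(\Fp,N)$ is a subquotient of the part of $\bar\E^{\otimes j}\otimes N$ with $a\leq pj$. That part is a finite sum of quotients of modules $L^{\otimes a}\otimes N$, and so is small.

The second statement has the same proof, as evaluation on a generator of $H^1(B\Z/p)$ identifies $L'$ with $\Sigma^{-1}\Lambda$.
\end{proof}

\subsection{Reading one digit}

For a digit $d\in\{0,\dots,p-1\}$ and a $\cP$--module $N$, define a $\cP$--module $T_dN$ by
$$(T_dN)^m=(\Fp\otimes_{\E}N)^{pm+d}.$$
The functor $T_d$ takes free modules to free modules, and
\begin{equation}\label{adjunction}
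\Hom_{\cP}(N,\Sigma^{pu+d}\Fp)=\Hom_{\cP}(T_dN,\Sigma^u\Fp).
\end{equation}
As $\cP$ is free over $\E$, the $j$th left derived functor $T_{j,d}$ of $T_d$ is given by $(T_{j,d}N)^m=\Tor^{\E}_{j,pm+d}(\Fp,N)$.

\begin{lem}\label{digit lem} Let $N$ be a small $\cP$--module.

\noindent{\bf (a)} \ $T_{j,d}N$ is small. If $N$ is concentrated in positive degrees, so is $T_{j,0}N$.

\noindent{\bf (b)} \ There exists $\ell$ such that every composite of at least $\ell$ of the functors $T_0,\dots,T_{p-1}$ takes $N$ to a module concentrated in degree $0$.

\noindent{\bf (c)} \ If $N$ is concentrated in degree $0$, then $T_0N=N$, and $T_dN=0$ for $d\neq0$.
\end{lem}
\begin{proof} Suppose that $M$ is a $\cP/\!/\E$--module and that $\Sigma^aM$ is unstable as a $\cP$--module. On $M^{pm+d}$, the operation $P^{pi}$ vanishes once $ei>m+\lfloor(a+d)/p\rfloor$. So the regraded summand of $M$ in degrees congruent to $d$ becomes unstable after $\lfloor(a+d)/p\rfloor$ suspensions. With Lemma \ref{tor lem}, this gives (a). Part (c) is clear.

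If $N$ is generated in degrees at most $g$, then $T_dN$ is generated in degrees at most $\lfloor g/p\rfloor$. So after boundedly many steps we reach one of finitely many small modules generated in degree $0$. Such a module is killed by $T_d$ for $d\neq0$, while $T_0$ replaces $a$ by $\lfloor a/p\rfloor$. After boundedly many further steps the module is unstable and generated in degree $0$, and thus is concentrated there.
\end{proof}

\section{The $E_2$--term}\label{E2 section}

Call $C$ a {\em small complex} if it is a chain complex of free $\cP$--modules, in nonnegative homological and internal degrees, with each $H_jC$ small. For any object $C$ of the derived category of $\cP$--modules, write $\Ext^{s,t}(C)$ for $\Ext_{\cP}^{s,t}(C,\Fp)$.

A free resolution of a small $\cP$--module is a small complex. Also $E_2^{s,t}(X)=\Ext^{s,t}(C)$ for a small complex $C$. To obtain it, take a free $\A$--resolution of $H^*X$, and when $p$ is odd apply $\Fp\otimes_{\E'}-$ and Lemma \ref{tor lem}.

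Fix a small complex $C$ and an integer $s$. For $0\leq t<p^k$ with digits $d_0,\dots,d_{k-1}$, let
$$C_{k,t}=T_{d_{k-1}}\cdots T_{d_0}C.$$
By (\ref{adjunction}),
\begin{equation}\label{ext digits}
\Ext^{*,p^ku+t}(C)=\Ext^{*,u}(C_{k,t}),
\end{equation}
and multiplication by $x\in H^{*,*}(\cP)$ on the right corresponds to multiplication by $F^k(x)$ on the left.

By a {\em word of weight $j$} with digits $d_0,\dots,d_{k-1}$ we mean a module
$$T_{j_k,d_{k-1}}\cdots T_{j_1,d_0}H_{j_0}C,\qquad j_0+\dots+j_k=j.$$
Induction on $k$, using Postnikov truncations, shows the following.

\medskip
\noindent$(*)$ \ {\em In the derived category, $C_{k,t}$ is a finite iterated extension of complexes with no homology in degrees at most $s$, and of objects $N[j]$, where $N$ is a word of weight $j\leq s$ with the digits of $t$.}
\medskip

\begin{lem}\label{finite lem} As $k$ and the digits vary, the words of weight at most $s$ fall into finitely many isomorphism classes.
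\end{lem}
\begin{proof} By Lemma \ref{digit lem}(b) and (c), the closure of a finite set of small modules under $T_0,\dots,T_{p-1}$ is finite. A word of weight at most $s$ involves at most $s$ other functors, and these are drawn from a finite list.
\end{proof}

So one $\ell$ serves in Lemma \ref{digit lem}(b) for all words of weight at most $s$. Note that the steps with $j_i=0$ in such a word form at most $s+1$ consecutive runs.

\begin{lem}\label{digit bound} $\Ext^{s,t}(C)=0$ if $t$ has more than $s+(s+1)\ell$ nonzero digits.
\end{lem}
\begin{proof} In a nonzero word, each run of steps with $j_i=0$ has nonzero digits only in its first $\ell$ places, by Lemma \ref{digit lem}(c). So all words of weight at most $s$ with the digits of $t$ are zero. Now use $(*)$ and (\ref{ext digits}).
\end{proof}

\begin{lem}\label{vanishing lem} Let $N$ be a small $\cP$--module concentrated in positive degrees. There exists $K$ such that $\Ext^{a,u}(N)=0$ whenever $a\leq s$ and $p^K$ divides $u$.
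\end{lem}
\begin{proof} Take $C$ to be a free resolution of $N$, and let $K=s+(s+1)\ell$. Consider a word of weight at most $s$ with $K$ digits, all zero. It contains a run of $\ell$ steps $T_0$. The module reached at the end of this run is concentrated in degree $0$. It is also concentrated in positive degrees, by Lemma \ref{digit lem}(a), and so it is zero. Again use $(*)$ and (\ref{ext digits}).
\end{proof}

\begin{lem}\label{product lem} Given $C$ and $s$, there exists $K$ such that, whenever $0\leq t<p^k$ and $p^K$ divides $u$, the map $x\otimes c\mapsto F^k(x)c$ is an isomorphism
$$\bigoplus_{a+b=s}H^{a,u}(\cP)\otimes\Ext^{b,t}(C)\ra\Ext^{s,p^ku+t}(C).$$
\end{lem}
\begin{proof} Let $M^+\subset M$ denote the part of a module or complex in positive internal degrees. This is an exact functor. Let $C'=C_{k,t}/C_{k,t}^+$.

The modules $N^+$, with $N$ a word of weight at most $s$, are small, and there are finitely many of them. Choose $K$ as in Lemma \ref{vanishing lem} for all of them. By $(*)$, $\Ext^{a,u}(C_{k,t}^+)=0$ for $a\leq s$, and so
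$$\Ext^{s,u}(C')\ra\Ext^{s,u}(C_{k,t})$$
is an isomorphism. The corresponding map in internal degree $0$ is an isomorphism in every cohomological degree. Finally, $C'$ is a complex of finite dimensional homology in each degree and of trivial modules concentrated in degree $0$. Thus $\Ext^{*,*}(C')$ is the free $H^{*,*}(\cP)$--module on $\Ext^{*,0}(C')=\Ext^{*,t}(C)$. The lemma follows from (\ref{ext digits}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{gap prop}] Part (a) is Lemma \ref{product lem} with $C$ a resolution of $\Fp$, $k=1$ and $t=0$.

For (b), first suppose that $t\geq0$. Write $n=p^ku$, where $p^K$ exactly divides $u$. Then $t<p^k$, and (b) follows from Lemma \ref{product lem} together with (a). If $t<0$, the domain is zero. The range is also zero for large $K$, by Lemma \ref{digit bound}, since $n+t$ has $K$ consecutive digits equal to $p-1$.
\end{proof}

\begin{cor}\label{bounded cor} For fixed $X$ and $s$, the dimension of $E_2^{s,\tau}(X)$ is bounded independently of $\tau$.
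\end{cor}
\begin{proof} Each of these groups is finite. By Proposition \ref{gap prop} we may shorten every run of zeros in $\tau$ to length at most $K$. By Lemma \ref{digit bound}, only finitely many nonzero groups then remain.
\end{proof}

\section{Background: spherical Witt vectors and ultraproducts}\label{witt section}

\subsection{Spherical Witt vectors}

An $\Fp$--algebra is {\em perfect} if it is commutative and its Frobenius is bijective. Lurie \cite[Example 5.2.7]{ell} constructs a functor $\W$ from perfect $\Fp$--algebras to connective $p$--complete $E_\infty$--rings, with $H\wedge\W(R)\simeq R$. It is characterized by the equivalence
$$\Map_{E_\infty}(\W(R),A)\simeq\Hom(R,\pi_0A/p)$$
for connective $p$--complete $A$. It preserves finite products.

We need an associative form of this property.

\begin{lem}\label{rigid lem} Let $A$ be a connective $E_1$--ring such that $p\cdot\pi_*A=0$ and $\pi_0A$ is central in $\pi_*A$. If $R$ is perfect, then
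$$\Map_{E_1}(\W(R),A)\ra\Hom(R,\pi_0A)$$
is an equivalence.
\end{lem}
\begin{proof} Let $W=\W(R)$. As $\pi_0W/p=R$, this is clear for discrete $A$. In general, $\tau_{\leq j}A\ra\tau_{\leq j-1}A$ is a square-zero extension by $\Sigma^jM$, where $M=\pi_jA$ \cite[7.4.1.28]{ha}. The lifts of a map $W\ra\tau_{\leq j-1}A$ are therefore the null homotopies of a point in the space of bimodule maps from $I_W$ to $\Sigma^{j+1}M$, where $I_W$ is the fiber of $W\wedge W\ra W$ \cite[7.3.5.1]{ha}. We show that this space is contractible.

By hypothesis $M$ is a symmetric $R$--bimodule. Also $H\wedge I_W=I_R$, the kernel of $R\otimes R\ra R$. So the space in question is
$$\Map_R(R\otimes^L_{R\otimes R}I_R,\Sigma^{j+1}M).$$
Higher $\Tor$ groups vanish for perfect rings \cite[Lemma 3.16]{bs}. Thus $R\otimes^L_{R\otimes R}R=R$, and $R\otimes^L_{R\otimes R}I_R=0$.
\end{proof}

A space of maps between cosimplicial objects is a limit of spaces of maps between their terms, so we have the following consequence.

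\begin{cor}\label{rigid cor} Let $R^\bullet$ be a cosimplicial perfect ring, and let $A^\bullet$ be a cosimplicial $E_1$--ring whose terms are as in the lemma. Then every cosimplicial ring map $R^\bullet\ra\pi_0A^\bullet$ lifts to a map $\W(R^\bullet)\ra A^\bullet$.
\end{cor}

\subsection{Ultraproducts}

Fix a nonprincipal ultrafilter on the natural numbers. `Almost all $i$' refers to it. For a sequence of groups or spectra $Y_i$, let
$$[Y_i]=\colim_U\prod_{i\in U}Y_i,$$
with $U$ running through the ultrafilter. We refer to \cite{bss} for this construction and its use in homotopy theory.

It is exact and lax symmetric monoidal, and $\pi_*[Y_i]=[\pi_*Y_i]$. As it commutes with the finite limits $\Tot_m$, the spectral sequence of an ultraproduct of cosimplicial spectra is the ultraproduct of their spectral sequences. Finally, if $V_i$ and $V'_i$ are $\Fp$--vector spaces and the $V_i'$ have bounded dimension, then $[V_i]\otimes[V_i']=[V_i\otimes V_i']$.

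\section{Proof of Theorem \ref{main thm}}\label{main section}

Suppose that the theorem fails for $X$, $s$ and $r$. For each $i$, choose an $i$--separated pair $(n_i,t_i)$ for which its conclusion fails. If $p$ and $n_i$ are odd, then $H^{*,n_i}(\cP)=0$, and for large $i$ all four groups in the square vanish by Proposition \ref{gap prop}. So we may assume that the $n_i$ are even.

Below, $\lambda$ runs through the nonnegative elements of $\Z[1/p]$. Each $\lambda n_i$ is an even integer for almost all $i$. If $\lambda>0$, then for any fixed $K$ and $j$, the pair $(\lambda n_i,t_i+j)$ is $K$--separated for almost all $i$.

The Adams spectral sequence is the spectral sequence of $\Hb\wedge X$. We use the usual identification of $\pi_*\Hb$ with the cosimplicial ring $\A_*^{\otimes\bullet}$, and of $\pi_*(\Hb\wedge X)$ with the module $\A_*^{\otimes\bullet}\otimes H_*X$ over it. Let
$$Y_\lambda^\bullet=[\Sigma^{-\lambda n_i-t_i}\Hb\wedge X],\qquad\text{so that}\qquad E_r^{a,j}(Y_\lambda)=[E_r^{a,\lambda n_i+t_i+j}(X)].$$
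Our plan is to identify $\bigoplus_\lambda E_r(Y_\lambda)$ with a spectral sequence on which the Frobenius acts.

\subsection{A cosimplicial perfect ring}

Let $R^m_\lambda$ consist of the classes $[x_i]$, with $x_i\in\cP_*^{\otimes m}$ homogeneous of degree $\lambda n_i$, that satisfy the following condition: for every $c$, $x_i$ is a $p^c$th power for almost all $i$. Then $R^\bullet=\bigoplus_\lambda R_\lambda^\bullet$ is a cosimplicial subring of $[\cP_*^{\otimes\bullet}]$. It is perfect, since the Frobenius maps $R_\lambda^m$ bijectively to $R^m_{p\lambda}$.

\begin{lem}\label{R lem} The inclusion induces an isomorphism $H^a(R^\bullet_\lambda)\cong[H^{a,\lambda n_i}(\cP)]$.
\end{lem}
\begin{proof} This is clear for $\lambda=0$. Otherwise, let $p^{v_i}$ be the largest power of $p$ dividing $n_i$. Consider the sequences $(c_i)$ with $c_i\leq v_i/2$ that tend to infinity along the ultrafilter. $R^\bullet_\lambda$ is the directed union, over these sequences, of the ultraproducts of the complexes of $p^{c_i}$th powers of degree $\lambda n_i$. Such an ultraproduct has cohomology $[H^{a,\lambda n_i/p^{c_i}}(\cP)]$, and its map to $[H^{a,\lambda n_i}(\cP)]$ is $[F^{c_i}]$. This is an isomorphism by Proposition \ref{gap prop}(a).
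\end{proof}

\subsection{Mapping in the Witt vectors}

Let $S[z^{\pm1}]=\bigvee_{j\in\Z}S^{2j}$ be the $E_1$--ring obtained as the Thom spectrum of the loop map $\Z\ra\operatorname{Pic}(S)$ sending $1$ to $S^2$. Let
$$A^\bullet=\tau_{\geq0}[\Hb\wedge S[z^{\pm1}]],$$
the connective cover of the ultraproduct of a constant sequence. The homotopy of $A^m$ is a graded commutative $\Fp$--algebra, and $\pi_0A^\bullet$ is the ultrapower of the even degree part of $\A_*^{\otimes\bullet}$. This contains $R^\bullet$. By Corollary \ref{rigid cor}, the inclusion lifts to a map $\W(R^\bullet)\ra A^\bullet$.

In the $i$th coordinate, project $S[z^{\pm1}]$ to its summand $S^{-\lambda n_i}$. We obtain a map of cosimplicial spectra
$$\W(R^\bullet)\ra[\Sigma^{-\lambda n_i}\Hb],$$
which on $\pi_0$ is reduction to $R^\bullet$ followed by projection to $R_\lambda^\bullet$. Now smash levelwise with $Y_0^\bullet$, and use the multiplication of the cosimplicial ring $\Hb$. This defines
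$$\Psi_\lambda:\W(R^\bullet)\wedge Y_0^\bullet\ra Y_\lambda^\bullet.$$

\begin{prop}\label{comparison prop} The maps $\Psi_\lambda$ induce an isomorphism of spectral sequences
$$E_r(\W(R^\bullet)\wedge Y_0^\bullet)\cong\bigoplus_\lambda E_r(Y_\lambda^\bullet),\qquad r\geq2.$$
\end{prop}
\begin{proof} Each $Y_0^m$ is an $H$--module. So the external product gives an isomorphism of cosimplicial groups
$$R^\bullet\otimes\pi_jY_0^\bullet\cong\pi_j(\W(R^\bullet)\wedge Y_0^\bullet).$$
In these terms, $\Psi_\lambda$ is projection to $R_\lambda^\bullet$ followed by levelwise multiplication. By the Eilenberg--Zilber theorem, Lemma \ref{R lem} and Corollary \ref{bounded cor},
$$E_2^{m,j}(\W(R^\bullet)\wedge Y_0^\bullet)=\bigoplus_\lambda\Big[\bigoplus_{a+b=m}H^{a,\lambda n_i}(\cP)\otimes E_2^{b,t_i+j}(X)\Big].$$
The map $\Psi_\lambda$ kills the summands other than the $\lambda$th, and on that one it is the cup product. This is an isomorphism onto $E_2^{m,j}(Y_\lambda)$: trivially when $\lambda=0$, and by Proposition \ref{gap prop}(b) when $\lambda>0$.

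Thus the $\Psi_\lambda$ define a map of spectral sequences to $\prod_\lambda E_r(Y_\lambda)$ which, for $r=2$, is an isomorphism onto the direct sum. The direct sum is a sub spectral sequence, and so the same is true for all $r$ by induction.
\end{proof}

\subsection{The Frobenius}

The Frobenius is an automorphism of the cosimplicial ring $R^\bullet$. Applying $\W$, it induces an automorphism of $\W(R^\bullet)\wedge Y_0^\bullet$, and so, by the proposition, an automorphism of the spectral sequence $\bigoplus_\lambda E_r(Y_\lambda)$.

On $E_2$, this automorphism carries the summand $\lambda=1$ to the summand $\lambda=p$ by the formula $[x_i\cdot c_i]\mapsto[F(x_i)\cdot c_i]$. In other words, the ultraproduct of the maps $\theta$ is an isomorphism of spectral sequences
$$[E_r^{*,n_i+t_i+*}(X)]\cong[E_r^{*,pn_i+t_i+*}(X)].$$
It therefore matches cycles with cycles and boundaries with boundaries, and it commutes with $d_r$. In the two bidegrees that concern us, the same must hold in the $i$th coordinate for almost all $i$, since otherwise a choice of witnesses to the failure would give a failure in the ultraproduct. This contradicts the choice of $(n_i,t_i)$, and Theorem \ref{main thm} is proved. \qed

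\section{Consequences}\label{consequences section}

\begin{proof}[Proof of Theorem \ref{finite thm}] Part (a) is Lemma \ref{digit bound}. For (b), take $K$ as in Theorem \ref{main thm}. Suppose that a number has a run of at least $K$ zeros below a nonzero digit. Write it as $n+t$, where $t$ is the part below the run. Then $(n,t)$ is $K$--separated, and $pn+t$ is obtained by lengthening the run by one. We can pass from $\bar\tau$ to $\tau$ by such moves.

If $\tau$ has at most $D$ nonzero digits, then $\bar\tau$ has at most $D(K+1)$ digits. A finite automaton can therefore record $\bar\tau$ while reading $\tau$, moving to a zero state if more than $D$ nonzero digits appear.
\end{proof}

\begin{proof}[Proof of Corollary \ref{family cor}] Let $x$ and $c$ have internal degrees $n$ and $t$. For any $K$, the pair $(p^kn,t)$ is $K$--separated for large $k$, and then $\theta(x_kc)=x_{k+1}c$. By Theorem \ref{main thm}, for each $r$ the truth of the statement `$x_kc$ survives to $E_r$' is independent of large $k$. This gives the dichotomy.

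In the second case, fix a large $k_0$. By Proposition \ref{gap prop}, $d_r(x_{k_0}c)$ is represented by a finite sum $\sum y_\alpha c_\alpha$ with $y_\alpha\in H^{*,p^{k_0}n}(\cP)$. Apply $\theta$ repeatedly, and let $y_{\alpha,k}=F^{k-k_0}(y_\alpha)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limit thm}] Proposition \ref{comparison prop} used only that the $n_i$ are even and that $(n_i,t_i)$ is $i$--separated. Apply it with $n_i=2p^i$ and $t_i=0$.

An ultraproduct of copies of a finite group is that group. So $E_r(Y_\lambda)=\mathbf E_r(2\lambda)$, and $\Hb\wedge X\ra Y_0^\bullet$ is an isomorphism on $E_2$. When $p$ is odd, $\mathbf E_r(u)=0$ unless $u$ is of the form $2\lambda$.

The formula $b\mapsto[b^{p^i}]$ defines a map of cosimplicial perfect rings $O^\bullet\ra R^\bullet$. In degree $u=2\lambda$, it induces on cohomology the map
$$\colim_kH^{*,p^ku}(\cP)\ra[H^{*,p^iu}(\cP)],$$
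which is an isomorphism by Proposition \ref{gap prop}(a). Thus
$$\W(O^\bullet)\wedge\Hb\wedge X\ra\W(R^\bullet)\wedge Y_0^\bullet$$
is an isomorphism of spectral sequences from $E_2$ on.
\end{proof}

\section{Steenrod operations and the New Doomsday Conjecture}\label{operations section}

Let $R^\bullet$ be any cosimplicial perfect ring. A basic operation $P$ acts on $H^*(R^\bullet)$ in two ways.

Firstly, it acts on the cohomology of every cosimplicial commutative $\Fp$--algebra, naturally and satisfying the Cartan formula \cite{may}. On cobar constructions this is the operation of the introduction, and on the cochains of a simplicial set it is the usual one. We keep the name $P$ for it.

Secondly, $H^s(R^\bullet)=\pi_{-s}\Tot(\W(R^\bullet)\wedge H)$, and so the map of spectra $P:H\ra\Sigma^dH$ induces a natural operation, which we call $P'$. We compare the two on $O^\bullet$ by restricting to finite groups.

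Let $O_m^\bullet\subset O^\bullet$ be the cobar construction on the perfection of $\Fp[\xi_1,\dots,\xi_m]$. Let $G_m=\operatorname{Spec}\Fp[\xi_1,\dots,\xi_m]$. For each power $q$ of $p$, evaluation at points maps $O_m^\bullet$ to the cosimplicial perfect ring of $\F_q$--valued cochains on the finite group $G_m(\F_q)$. The next lemma is a standard kind of comparison of rational and finite group cohomology; compare \cite{cpsk}.

\begin{lem}\label{injective lem} The map $H^*(O_m^\bullet)\ra\prod_qH^*(G_m(\F_q);\F_q)$ is injective.
\end{lem}
\begin{proof} Let $C^\bullet$ be the cobar construction on $\Fp[\xi_1,\dots,\xi_m]$, and let $0\neq w\in H^s(O_m^\bullet)$. Fix a large $a$. After applying a power of the Frobenius, we may assume that $w$ comes from $H^s(C^\bullet)$ and that its homogeneous components have degrees divisible by $p^a$. Choose $q\geq p^a$ with $q-1$ larger than these degrees.

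The cochains on $G_m(\F_q)$ are $C^\bullet/(\xi_i^q-\xi_i)\otimes\F_q$. The complex $C^\bullet/(\xi_i^q-\xi_i)$ is graded modulo $q-1$ and filtered by degree. Its associated graded complex is $C^\bullet/(\xi_i^q)$, which agrees with $C^\bullet$ in degrees less than $q$. So if $w$ maps to zero, a nonzero component of $w$, of degree $n$ say, is hit in the resulting spectral sequence. It must be hit from $H^{s-1}(C^\bullet/(\xi_i^q))$ in degree $n+j(q-1)$, for some $j\geq1$.

By the May spectral sequence \cite[\S3.2]{ravenel}, this cohomology is concentrated in degrees that are sums of at most $s$ numbers $|\xi_i|p^f$ with $i\leq m$ and $p^f\leq q$. With $c=s|\xi_m|$, such a degree is at most $cq$ and has digit sum at most $c$. Thus $j\leq2c$. But $n+j(q-1)\equiv p^a-j$ modulo $p^a$, and the digit sum of $p^a-j$ exceeds $c$ once $a$ is large in terms of $c$. This is a contradiction.
\end{proof}

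\begin{lem}\label{operations lem} On $H^*(O^\bullet)$ we have $P=\pm F\circ P'$.
\end{lem}
\begin{proof} Since $O^\bullet=\colim O_m^\bullet$, it is enough, by naturality and Lemma \ref{injective lem}, to check this on the $\F_q$--valued cochains of a finite group $\Gamma$. As $\W$ preserves finite products, the spectrum $\Tot(\W(-)\wedge H)$ is here the spectrum of maps from $B\Gamma_+$ to $\W(\F_q)\wedge H$. So on $H^*(\Gamma;\Fp)\otimes\F_q$, up to the sign conventions for $P$, we have
$$P'(w\otimes\alpha)=Pw\otimes\alpha,\quad F(w\otimes\alpha)=w\otimes\alpha^p,\quad P(w\otimes\alpha)=Pw\otimes\alpha^p.$$
The last formula holds by the Cartan formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{doomsday thm}] Let $\bar x\in H^s(O^\bullet)$ be the class of $x$. The hypothesis says that $P\bar x\neq0$. Suppose that the conclusion fails. By Corollary \ref{family cor}, $x_k$ then survives to $E_{d+2}$ for all large $k$. By Theorem \ref{limit thm}, $\bar x\otimes1$ is represented by an element of
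$$\pi_{-s}\Tot_{s+d+1}(\W(O^\bullet)\wedge\Hb).$$

For a bicosimplicial spectrum, there is a natural map from $\Tot_{a+b}$ of the diagonal to $\Tot_a\Tot_b$. Take $a=s+d$ and $b=1$. We deduce that $\bar x$ lifts along
$$\Tot_{s+d}(\W(O^\bullet)\wedge\Tot_1\Hb)\ra\Tot_{s+d}(\W(O^\bullet)\wedge H).$$

Now the composite $\Tot_1\Hb\ra H\xrightarrow{P}\Sigma^dH$ is null. Indeed, the first map equalizes the two cofaces $H\ra H\wedge H$. Composing these with $1\wedge P$ and then the multiplication gives $P$ for one of them, and $0$ for the other.

Since $H^{s+d}(O^\bullet)$ embeds in $\pi_{-s-d}\Tot_{s+d}(\W(O^\bullet)\wedge H)$, we conclude that $P'\bar x=0$. By Lemma \ref{operations lem}, $P\bar x=0$, which is a contradiction.
\end{proof}

We close with examples, which also show the limits of these results.

\begin{ex} At $p=2$, $Sq^1h_k=h_k^2$ is nonzero for all $k$. Theorem \ref{doomsday thm} gives $d_2h_k\neq0$ for large $k$, in agreement with Adams' differential.
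\end{ex}

\begin{ex} Let $M=H^*X$, and let $h_k$ be the family dual to the operations $P^{p^k}$. The class $h_k\cdot1\in\Ext^1_{\A}(M,M)$ classifies, up to suspension, the tensor product of $M$ with the subquotient $\langle y^{p^k},y^{p^{k+1}}\rangle$ of $\Lambda$. Modules of this kind are the subject of Kuhn's local realization problem \cite{k95}. The obstructions to realizing this one as the cofiber of a self map of $X$ are the differentials on $h_k\cdot1$ in the spectral sequence of $DX\wedge X$. By Corollary \ref{family cor}, the obstruction on any given page is independent of large $k$.
\end{ex}

\begin{ex} For $k\geq1$, the class $h_k^2$ at $p=2$ is killed by every basic operation of positive degree, so Theorem \ref{doomsday thm} says nothing about it. By \cite{hhr} it supports a differential for $k\geq7$. Corollary \ref{family cor} shows that these differentials are either eventually given by one formula, or have lengths tending to infinity. We do not know which.
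\end{ex}

\begin{rem} By Theorem \ref{limit thm}, every nonzero family in the sphere eventually supports a differential of fixed length if and only if no nonzero class of $H^s(O^\bullet)$, $s>0$, is a permanent cycle for $\W(O^\bullet)\wedge\Hb$. If $O^\bullet$ is replaced by the cochains of a finite group, the corresponding statement follows from the vanishing of its stable cohomotopy in positive degrees, which is part of Carlsson's theorem \cite{carlsson}. What remains of the uniform form of the New Doomsday Conjecture is thus an analogue of the Segal conjecture for $\operatorname{Spec}\cP_*$. We have not been able to pass from the finite groups $G_m(\F_q)$ to their inverse limit, which is torsion free.
\end{rem}

\end{document}
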